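\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{\bf On the reverse form of Ball's Santal\'o-type inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every symmetric convex body $K$ in $\R^n$ satisfies
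$$\int_K\int_{K^\circ}\langle x,y\rangle^2\,dy\,dx\geq\big(1-Cn^{-1/3}\big)\int_{B_\infty^n}\int_{B_1^n}\langle x,y\rangle^2\,dy\,dx,$$
where $C$ is an absolute constant. For $n\leq4$ we prove the inequality without the error term, and equality characterizes the Hanner polytopes. Thus the conjectured Mahler-type counterpart of Ball's inequality holds asymptotically, and it holds exactly in dimensions three and four.

More generally, we give an asymptotically sharp Gaussian lower bound for the distribution of $|\langle x,y\rangle|$ on $K\times K^\circ$, so that the cube is asymptotically minimal for every power $|\langle x,y\rangle|^p$, $p>0$. The argument includes a new proof of the symmetric Mahler inequality, in which no conformal map is used.
\end{abstract}

\section{Introduction}

We work in $\R^n$ with the standard inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$, and $|\cdot|$ stands for Lebesgue measure. The Euclidean unit ball is $B_2^n$, its volume is $\omega_n$, the cube $[-1,1]^n$ is $B_\infty^n$, and $\R^n_+=[0,\infty)^n$. A convex body $K$ is symmetric if $K=-K$. Its support function and its polar body are
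$$h_K(y)=\max_{x\in K}\langle x,y\rangle,\qquad K^\circ=\{y\in\R^n:h_K(y)\leq1\},$$
and $B_1^n=(B_\infty^n)^\circ$. A Hanner polytope is an invertible linear image of a body built from symmetric segments by Cartesian products and polarity. The letter $Z$ denotes a standard Gaussian random variable.

The following strengthening of the Blaschke-Santal\'o inequality was proposed by Ball \cite{Bal,Bal2} in 1986 and was recently proved in \cite{BPS}.

\begin{oldtheorem}[B\"or\"oczky, Patsalos, Saroglou]\label{thm-BPS}
Among symmetric convex bodies $K\subseteq\R^n$, the integral $\int_K\int_{K^\circ}\langle x,y\rangle^2\,dy\,dx$ is maximal precisely for ellipsoids.
\end{oldtheorem}

This paper is about the minimum of the same integral. For the volume product, the corresponding question is Mahler's problem, which was solved in the recent preprint \cite{OAI}. It is convenient to normalize the two functionals as
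\begin{align}
\M(K)&=\frac{n!}{4^n}\,|K|\,|K^\circ|=4^{-n}\int_K\int_{\R^n}e^{-h_K(y)}\,dy\,dx,\label{def-M}\\
\B(K)&=\frac{(n+2)!}{4^n}\int_K\int_{K^\circ}\langle x,y\rangle^2\,dy\,dx=4^{-n}\int_K\int_{\R^n}\langle x,y\rangle^2e^{-h_K(y)}\,dy\,dx.\label{def-B}
\end{align}
Both are invariant under linear maps and under polarity. Moreover, $\M$ is multiplicative and $\B/\M$ is additive under Cartesian products. Hence $\M=1$ and $\B=2n/3$ for all Hanner polytopes in $\R^n$.

\begin{oldtheorem}[OpenAI]\label{thm-Mahler}
Every symmetric convex body $K\subseteq\R^n$ satisfies $\M(K)\geq1$, with equality if and only if $K$ is a Hanner polytope.
\end{oldtheorem}

The statement that relates to Theorem~\ref{thm-Mahler} as Theorem~\ref{thm-BPS} relates to the Blaschke-Santal\'o inequality is the following. It is the trace form of a matrix inequality conjectured by Li, Wan, Zhang \cite{LWZ}.

\begin{conjecture}\label{conj}
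Every symmetric convex body $K\subseteq\R^n$ satisfies $\B(K)\geq2n/3$; that is,
\begin{equation}\label{eq-conj}
\int_K\int_{K^\circ}\langle x,y\rangle^2\,dy\,dx\geq\int_{B_\infty^n}\int_{B_1^n}\langle x,y\rangle^2\,dy\,dx.
\end{equation}
\end{conjecture}

Li, Wan, Zhang \cite{LWZ} prove their conjecture in the plane and for unconditional bodies. For unconditional bodies, \eqref{eq-conj} and its analogue for all even powers also appear in Faifman, Vernicos, Walsh \cite{FVW}, as consequences of an inequality of Fradelizi and Meyer. For general bodies, one may compare the moments of inertia of $K$ and $K^\circ$ with those of balls, which gives
$$\int_K\int_{K^\circ}\langle x,y\rangle^2\,dy\,dx\geq\frac{n}{(n+2)^2}\,\omega_n^{-4/n}\big(|K|\,|K^\circ|\big)^{1+2/n}.$$
Together with Theorem~\ref{thm-Mahler}, this yields \eqref{eq-conj} up to a factor that tends to $6/\pi^2$. Our first result removes this loss.

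\begin{theorem}\label{thm-asym}
There is an absolute constant $C$ such that every symmetric convex body $K\subseteq\R^n$ satisfies
$$\int_K\int_{K^\circ}\langle x,y\rangle^2\,dy\,dx\geq\big(1-Cn^{-1/3}\big)\int_{B_\infty^n}\int_{B_1^n}\langle x,y\rangle^2\,dy\,dx.$$
\end{theorem}

In low dimensions we obtain the exact inequality.

\begin{theorem}\label{thm-low}
If $n\leq4$ and $K\subseteq\R^n$ is a symmetric convex body, then
\begin{equation}\label{eq-low}
\B(K)\geq\frac{2n}3+\frac29\big(\M(K)-1\big).
\end{equation}
In particular, \eqref{eq-conj} holds for $n\leq4$, with equality if and only if $K$ is a Hanner polytope.
\end{theorem}

The asymptotic statement is not special to the second moment. On $B_\infty^n\times B_1^n$, the pairing $\langle x,y\rangle$ is approximately Gaussian with variance $2/(3n)$. We show that this Gaussian bounds the tails from below for every symmetric body.

\begin{theorem}\label{thm-tail}
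There is a sequence $\varepsilon_n\to0$ such that for every symmetric convex body $K\subseteq\R^n$ and every $t\geq0$,
$$\Big|\Big\{(x,y)\in K\times K^\circ:\ |\langle x,y\rangle|\geq t\sqrt{\tfrac2{3n}}\Big\}\Big|\geq\frac{4^n}{n!}\big(\mathbb P(|Z|\geq t)-\varepsilon_n\big).$$
\end{theorem}

\begin{corollary}\label{cor-p}
For each fixed $p>0$, the minimum over symmetric convex bodies $K\subseteq\R^n$ satisfies
$$\min_K\int_K\int_{K^\circ}|\langle x,y\rangle|^p\,dy\,dx=(1-o(1))\int_{B_\infty^n}\int_{B_1^n}|\langle x,y\rangle|^p\,dy\,dx\qquad\mbox{as }n\to\infty.$$
\end{corollary}

We do not prove the exact inequality \eqref{eq-conj} for $n\geq5$, and we do not treat the matrix conjecture of \cite{LWZ}. However, the following stability version of Theorem~\ref{thm-asym} shows that a counterexample in high dimension would have almost minimal volume product.

\begin{theorem}\label{thm-stab}
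There are absolute constants $c,C>0$ such that every symmetric convex body $K\subseteq\R^n$ satisfies
\begin{equation}\label{eq-stab}
\frac3{2n}\,\B(K)\geq1-Cn^{-1/3}+c\,\frac{(\M(K)-1)^3}{\M(K)^2}.
\end{equation}
In particular, \eqref{eq-conj} holds whenever $\M(K)\geq1+C'n^{-1/9}$, where $C'$ is an absolute constant.
\end{theorem}

Our starting point is a construction of \cite{OAI}. A planar convex body assigns to each $x\in K$ a family of non-overlapping simplices in $K^\circ$, and their total volume, integrated over $x$, is a sum of feasibility probabilities. In \cite{OAI} this sum is bounded from below by a Lelong number estimate, for one particular conformal image of the disc. We need the same bound for the region between two parabolic arcs and for a family of shears of it. We obtain it from a monotonicity principle for linear programs, applied along the three-term recurrence of a system of orthogonal polynomials. The shears then give a one-parameter family of decompositions of $K\times\R^n$. Differentiating in the parameter leads to Theorem~\ref{thm-low}, and averaging over it leads to the other results.

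The decompositions are constructed in Sections~\ref{secLoops}--\ref{secShear}, and they are applied in Sections~\ref{secLow}--\ref{secTail}. The inequality in Theorem~\ref{thm-Mahler} is obtained on the way. Its equality case is quoted only for the equality case of Theorem~\ref{thm-low}.

\section{Convex loops and their mass}\label{secLoops}

Let $\T=\R/4\mathbb Z$, and let $\F$ be the space of Lipschitz functions $p:\R\to\R$ with $p(\theta+2)=-p(\theta)$. We call $p\in\F$ {\it unimodal} if $p'>0$ almost everywhere on some interval of length $2$. Since $p'(\theta+2)=-p'(\theta)$, we have the following criterion.
\begin{equation}\label{criterion}
\parbox{0.82\textwidth}{If on some interval of length $2$ the derivative $p'$ is nonzero almost everywhere and changes sign at most once, then $p$ is unimodal.}
\end{equation}

\begin{definition}
A {\it loop} is a pair $\gamma=(p,\ell)\in\F^2$ such that every nontrivial linear combination of $p$ and $\ell$ is unimodal.
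\end{definition}

A loop meets each line for at most two parameters in $\T$. Hence it is a one-to-one parametrization of the boundary of a symmetric, strictly convex body $L_\gamma\subseteq\R^2$.

Let $N\geq n$, and let $b=(b_1,\dots,b_N)$ be a system of vectors in $\R^n$, any $n$ of which are linearly independent. Set
\begin{equation}\label{def-K}
K=\{x\in\R^n:|\langle b_j,x\rangle|\leq1,\ j=1,\dots,N\}.
\end{equation}
For $z=(x,\eta)\in\R^n\times\R^n$, write $b_jz=(\langle b_j,x\rangle,\langle b_j,\eta\rangle)\in\R^2$. Given an $n$-element set $I\subseteq\{1,\dots,N\}$ and $\theta\in\T^I$, let $z_I(\theta)$ be the solution of $b_iz=\gamma(\theta_i)$, $i\in I$. The {\it mass} of $\gamma$ with respect to $b$ is
$$S(\gamma)=4^{-n}\sum_I|\Gamma_I|,\qquad\Gamma_I=\{\theta\in\T^I:\ b_jz_I(\theta)\in L_\gamma\mbox{ for all }j\}.$$
For the boundary values of a conformal map, this is the sum of feasibility probabilities in \cite{OAI}. Clearly
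\begin{equation}\label{GL2}
S(T\gamma)=S(\gamma),\qquad T\in GL(2).
\end{equation}

We say that $b$ is {\it generic} for $\gamma$ if for all $I$ and $j\notin I$, the set of $\theta$ with $b_jz_I(\theta)\in\partial L_\gamma$ is null. When $\theta$ and $(b_i)_{i\in I}$ are fixed, each ray from the origin contains at most one $b_j$ with $b_jz_I(\theta)\in\partial L_\gamma$. So by Fubini's theorem, almost every $b$ is generic for a given loop, and hence for countably many given loops. By dominated convergence,
\begin{equation}\label{continuity}
S(\gamma_k)\to S(\gamma)\quad\mbox{if the loops $\gamma_k$ tend uniformly to a loop $\gamma$ for which $b$ is generic.}
\end{equation}

We next describe the mass in terms of fans. Let $\gamma=(p,\ell)$ be a loop with $\max p=1$ and $\int_\T\ell p'>0$. On an interval where $p$ increases from $-1$ to $1$, define $f$ and $q$ by $f(p)=\ell$ and $q(p)=p'$. The sign condition says that this is the upper arc, so
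$$L_\gamma=\{(s,t):\ |s|\leq1,\ -f(-s)\leq t\leq f(s)\}.$$
A {\it signed basis} is an $n$-tuple $J=(J_1,\dots,J_n)=(\pm b_{i_1},\dots,\pm b_{i_n})$ with $i_1<\dots<i_n$. For $\sigma\in[-1,1]^n$, define $x_J(\sigma),\eta_J(\sigma)\in\R^n$ by
$$\langle J_i,x_J(\sigma)\rangle=\sigma_i,\qquad\langle J_i,\eta_J(\sigma)\rangle=f(\sigma_i),\qquad i=1,\dots,n.$$
Let $\Sigma_J(f)$ be the set of $\sigma$ for which $z=(x_J(\sigma),\eta_J(\sigma))$ satisfies $b_jz\in L_\gamma$ for all $j$. Splitting each factor $\T$ into its two arcs gives
\begin{equation}\label{mass-sigma}
4^nS(\gamma)=\sum_J\int_{\Sigma_J(f)}\prod_{i=1}^n\frac1{q(\sigma_i)}\,d\sigma.
\end{equation}

\begin{lemma}\label{lem-fan}
Let $\gamma$ be as above, and let $b$ be generic for $\gamma$. For almost every $(x,y)\in K\times\R^n$ there is a unique triple $(J,\sigma,\tau)$ with $\sigma\in\Sigma_J(f)$, $\tau\in\R^n_+$, $x=x_J(\sigma)$ and $y=\sum_i\tau_iJ_i$. This representation of $y$ minimizes $\sum_vt_vf(\langle v,x\rangle)$ among all representations $y=\sum_vt_vv$ with $v\in\{\pm b_1,\dots,\pm b_N\}$ and $t_v\geq0$. Moreover, for every nonnegative or integrable $F$,
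\begin{equation}\label{eq-fan}
\int_K\int_{\R^n}F(x,y)\,dy\,dx=\sum_J\int_{\Sigma_J(f)}\int_{\R^n_+}F\Big(x_J(\sigma),\sum_i\tau_iJ_i\Big)\,d\tau\,d\sigma.
\end{equation}
\end{lemma}
\begin{proof}
For $x\in{\rm int}\,K$, consider the polytope
$$Y(x)=\{\eta\in\R^n:\ \langle v,\eta\rangle\leq f(\langle v,x\rangle)\mbox{ for all }v\in\{\pm b_1,\dots,\pm b_N\}\}.$$
It is nonempty, as it contains $f(1)x$. If $x=x_J(\sigma)$, then $\sigma\in\Sigma_J(f)$ means that the constraints in $J$ are tight at a vertex of $Y(x)$, namely at $\eta_J(\sigma)$. The constraints of $b_j$ and $-b_j$ cannot be tight together. So by genericity, for almost every $x$ exactly $n$ constraints are tight at each vertex. The normal cones at the vertices are then the cones spanned by these bases $J$, and they tile $\R^n$. This proves the first claim. It also proves \eqref{eq-fan}, because the Jacobians of $\sigma\mapsto x_J(\sigma)$ and $\tau\mapsto\sum_i\tau_iJ_i$ are reciprocal. Finally, for any representation of $y$,
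$$\sum_i\tau_if(\sigma_i)=\langle y,\eta_J(\sigma)\rangle=\sum_vt_v\langle v,\eta_J(\sigma)\rangle\leq\sum_vt_vf(\langle v,x\rangle),$$
which is the minimality.
\end{proof}

The following monotonicity principle is our main tool.

\begin{lemma}\label{lem-mono}
Let $c\geq0$. Assume that $(p,\ell)$ and $(p,p'+c\ell)$ are loops for which $b$ is generic, and that $\int_\T\ell p'>0$. Then
$$S(p,p'+c\ell)\geq S(p,\ell).$$
\end{lemma}
\begin{proof}
After multiplying $p$ and $\ell$ by a constant, we have $\max p=1$. As $\int_\T(p'+c\ell)p'>0$, Lemma~\ref{lem-fan} applies to both loops. They have the same $q$, and their upper arcs are the graphs of $f$ and $q+cf$.

For almost every $(x,y)$, let $(t_v)$ and $(\tilde t_v)$ be the two representations of $y$, and abbreviate $f_v=f(\langle v,x\rangle)$, $q_v=q(\langle v,x\rangle)$. Minimality gives
$$\sum t_vf_v\leq\sum\tilde t_vf_v,\qquad\sum\tilde t_v(q_v+cf_v)\leq\sum t_v(q_v+cf_v),$$
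and therefore $\sum\tilde t_vq_v\leq\sum t_vq_v$. On the other hand, \eqref{mass-sigma} and \eqref{eq-fan} show that
$$4^nS(p,\ell)=\int_K\int_{\R^n}e^{-\sum t_vq_v}\,dy\,dx,\qquad4^nS(p,p'+c\ell)=\int_K\int_{\R^n}e^{-\sum\tilde t_vq_v}\,dy\,dx,$$
and the lemma follows.
\end{proof}

There is one loop whose mass we estimate directly. The next lemma is the boundary feasibility lemma of \cite{OAI} for the identity map, and we recall its proof in this homogeneous case. It is closely related to Baran's formula \cite{Bar} for the equilibrium measure of $K$.

\begin{lemma}\label{lem-circle}
The circle $\gamma(\theta)=(\cos\frac{\pi\theta}2,\sin\frac{\pi\theta}2)$ satisfies $S(\gamma)\geq1$.
\end{lemma}
\begin{proof}
Identify $z$ with $x+i\eta\in\C^n$, and for $d\in\mathbb N$ let $F(z)=((b_jz)^d)_{j=1}^N$. This map is homogeneous and vanishes only at the origin. By B\'ezout's theorem its image, counted with multiplicity, is a complex cone of dimension $n$ and degree $d^n$. In each ball about the origin, such a cone has $d^n$ times the volume of an $n$-dimensional complex subspace (see \cite{GH}). By the Cauchy-Binet formula,
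$$(\pi d)^n=\sum_I\int_{\C^n}e^{-\|F(z)\|^2}\big|\det(\partial F_i/\partial z_k)_{i\in I,\,k\leq n}\big|^2\,dz.$$
In the term indexed by $I$, substitute $b_kz=\tau_k^{1/(2d)}e^{i\pi\theta_k/2}$ for $k\in I$. We get
$$4^n=\sum_I\int_{\T^I}\int_{\R_+^I}\exp\Big(-\sum_{k\in I}\tau_k-\sum_{j\notin I}|b_jz|^{2d}\Big)\,d\tau\,d\theta.$$
As $d\to\infty$, we have $z\to z_I(\theta)$ for almost every $\tau$, so the integrand tends to zero if $\theta\notin\Gamma_I$. The integrand is at most $e^{-\sum\tau_k}$, and we conclude that $4^n\leq\sum_I|\Gamma_I|$.
\end{proof}

\section{A lower bound for the mass}\label{secChain}

Let $u\in\F$ be the function with $u(\theta)=\theta$ on $[-1,1]$. By \eqref{criterion}, $(u,\ell)$ is a loop whenever $\ell\in\F$ is strictly convex or strictly concave on $[-1,1]$. The aim of this section is the following statement.

\begin{proposition}\label{prop-mass}
Let $\varrho$ be a nonzero positive measure on $\R$ with $\int\cosh\beta\,d\varrho(\beta)<\infty$, and let $\ell\in\F$ satisfy
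$$\ell''(\theta)=\int_\R e^{\beta\theta}\,d\varrho(\beta),\qquad-1<\theta<1.$$
Then $S(u,\ell)\geq1$ for almost every $b$.
\end{proposition}

Only countably many loops occur in the proof, so we may assume that $b$ is generic for all of them. For $\beta\in\R$ and $p\in\F$, set
$$R_\beta p(\theta)=\frac1{1+e^{2\beta}}\int_0^2e^{\beta t}p(\theta-t)\,dt.$$
Then $R_\beta p\in\F$ and $(R_\beta p)'=\beta R_\beta p+p$. In terms of Fourier series, $R_\beta$ multiplies the coefficient of $e^{\zeta\theta}$ by $1/(\zeta-\beta)$, where $\zeta=i\pi k/2$ and $k$ is odd. The next lemma is a simple case of the classical variation diminishing property (cf.\ Mairhuber, Schoenberg, Williamson \cite{MSW}).

\begin{lemma}\label{lem-R}
If $p$ is unimodal, then so is $R_\beta p$. Moreover, $(R_\beta u)''=e^{\beta\theta}/\cosh\beta$ on $(-1,1)$.
\end{lemma}
\begin{proof}
The function $g=(R_\beta p)'$ belongs to $\F$ and satisfies $(e^{-\beta\theta}g)'=e^{-\beta\theta}p'$. Thus $e^{-\beta\theta}g$ is strictly increasing on an interval of length $2$, and \eqref{criterion} applies. If $p=u$, then $g'=\beta g+1$ on $(-1,1)$, so $g'=ce^{\beta\theta}$ there. The relation $g(1)+g(-1)=0$ gives $c\cosh\beta=1$.
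\end{proof}

We first treat loops of a special form. We use repeated integration, as in the usual proof of the Sturm-Hurwitz theorem.

\begin{lemma}\label{lem-power}
If $(p,p')$ is a loop, then $S(p,p')\geq1$ for almost every $b$.
\end{lemma}
\begin{proof}
Let $g_j=R_0^jp$, so that $g_{j+1}'=g_j$. By Lemma~\ref{lem-R}, each pair $(g_j,g_j')=(R_0^jp,R_0^jp')$ is a loop. As $\int_\T(-g_{j+1})g_j'=\int_\T g_j^2>0$, Lemma~\ref{lem-mono} with $c=0$ and \eqref{GL2} give
$$S(g_j,g_j')\geq S(g_j,-g_{j+1})=S(g_{j+1},g_{j+1}').$$
The first harmonic $g$ of $p$ is nonzero. Indeed, if $p$ increases on $[\theta_0,\theta_0+2]$, then the integral of $p'(\theta)\sin\frac{\pi(\theta-\theta_0)}2$ over $\T$ is positive. The operator $(\frac\pi2R_0)^4$ multiplies the $k$th Fourier coefficient by $k^{-4}$. Hence $(\frac\pi2)^{4j}(g_{4j},g_{4j}')$ tends uniformly to $(g,g')$, which is a linear image of the circle. We conclude by \eqref{GL2}, \eqref{continuity} and Lemma~\ref{lem-circle}.
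\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-mass}]
The function $\ell''$ is a uniform limit on $[-1,1]$ of finite positive combinations of exponentials. So by \eqref{continuity}, we may assume that $\varrho$ has finitely many atoms, say $r$. Let $\nu$ be the probability measure proportional to $\cosh\beta\,d\varrho(\beta)$. Let $P_0=1,P_1,\dots,P_r$ be its monic orthogonal polynomials, where $P_r$ vanishes on the support of $\nu$. Define
$$p_{-1}=u,\qquad p_k=\int P_k(\beta)\,R_\beta u\,d\nu(\beta),\quad k=0,\dots,r.$$
Thus $p_r=0$. By Lemma~\ref{lem-R}, $\ell$ is a positive multiple of $p_0$ plus an element of $\F$ that is affine on $[-1,1]$. Such an element is a multiple of $u$, and hence $S(u,\ell)=S(p_0,p_{-1})$.

The three-term recurrence reads $\beta P_k=P_{k+1}+\alpha_kP_k+c_kP_{k-1}$, where $P_{-1}=0$ and $c_1,\dots,c_{r-1}>0$. Set $c_0=1$. Since $(R_\beta u)'=\beta R_\beta u+u$, and $\int P_k\,d\nu=0$ for $k\geq1$, we obtain
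\begin{equation}\label{recurrence}
p_k'=p_{k+1}+\alpha_kp_k+c_kp_{k-1},\qquad k=0,\dots,r-1.
\end{equation}

We claim that $\gamma_k=(p_k,p_{k-1})$ is a loop for $k=0,\dots,r-1$. This is clear for $k=0$. For $k\geq1$, let $Q$ be a nontrivial linear combination of $P_k$ and $P_{k-1}$. Its degree is at most $k<r$, so it does not vanish on the whole support of $\nu$. It is orthogonal to all polynomials of degree at most $k-2$, so it changes sign at least $k-1$ times. Hence all its roots $\beta_1,\dots,\beta_d$ are real.

Next, $(Q(\zeta)-Q(\beta))/(\zeta-\beta)$ is a polynomial in $\beta$ of degree at most $k-1$, and its coefficient of $\beta^{k-1}$ does not depend on $\zeta$. By orthogonality, there is a real constant $\kappa$ such that
$$Q(\zeta)\int\frac{Q(\beta)}{\zeta-\beta}\,d\nu(\beta)=\kappa+\int\frac{Q(\beta)^2}{\zeta-\beta}\,d\nu(\beta).$$
Comparing Fourier coefficients, we see that $\int Q(\beta)R_\beta u\,d\nu$ is a nonzero multiple of
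$$R_{\beta_1}\cdots R_{\beta_d}\Big(\kappa u+\int Q(\beta)^2R_\beta u\,d\nu(\beta)\Big).$$
By Lemma~\ref{lem-R}, the function in parentheses is strictly convex on $[-1,1]$, hence unimodal, and the operators $R_{\beta_i}$ preserve unimodality. This proves the claim.

To check the orientations, let $A_k=-\int_\T p_{k+1}p_k'=\int_\T p_kp_{k+1}'$. Multiplying \eqref{recurrence} by $p_k'$ and integrating gives $c_kA_{k-1}=A_k+\int_\T(p_k')^2$. Since $A_{r-1}=0$, it follows that $A_k>0$ for $k\leq r-2$. Now \eqref{GL2}, \eqref{recurrence} and Lemma~\ref{lem-mono} yield
$$S(\gamma_k)=S(p_k,p_k'-p_{k+1})\geq S(p_k,-p_{k+1})=S(\gamma_{k+1}),\qquad0\leq k\leq r-2.$$
Finally, $S(\gamma_{r-1})=S(p_{r-1},p_{r-1}')\geq1$ by \eqref{recurrence} and Lemma~\ref{lem-power}.
\end{proof}

\section{Sheared parabolas}\label{secShear}

From now on, $f(s)=(1-s^2)/2$ and $\Sigma_J=\Sigma_J(f)$. For $|a|<1$ and $\sigma\in[-1,1]^n$, set
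$$s_a(s)=s+af(s),\qquad\Pi_a(\sigma)=\prod_{i=1}^n(1-a\sigma_i),\qquad m_1=\sum_{i=1}^n\sigma_i,\qquad m_2=\sum_{i=1}^n\sigma_i^2.$$
The map $s_a$ is an increasing bijection of $[-1,1]$ with derivative $1-as$. Let $\mu$ be the measure on $[-1,1]^n$ with density $4^{-n}\sum_J\mathbf 1_{\Sigma_J}$. For $\tau\in\R^n_+$, let $h_J(\tau)=h_K(\sum_i\tau_iJ_i)$. Since $h_K$ is sublinear and $h_K(\pm b_j)\leq1$,
\begin{equation}\label{gap}
\textstyle\sum_i\tau_i-h_J(\tau)\ \mbox{ is nonnegative, and nondecreasing in each }\tau_i.
\end{equation}

\begin{proposition}\label{prop-shear}
For almost every $b$, the polytope \eqref{def-K} has the following two properties for all $a\in(-1,1)$. First,
\begin{equation}\label{Sa}
S_a:=\int\Pi_a\,d\mu\geq1.
\end{equation}
Second, if $\Phi$ is a Borel function on $\R^2$ and the integrand on the left is nonnegative or integrable, then
\begin{equation}\label{decomp}
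\int_K\int_{\R^n}\Phi\big(\langle x,y\rangle,h_K(y)\big)\,dy\,dx=\sum_J\int_{\Sigma_J}\int_{\R^n_+}\Phi\Big(\sum_i\tau_is_a(\sigma_i),h_J(\tau)\Big)\,\Pi_a(\sigma)\,d\tau\,d\sigma.
\end{equation}
\end{proposition}
\begin{proof}
Define $f_a$ on $[-1,1]$ by $f_a(s_a(s))=f(s)$, and extend it to an element of $\F$. If $\theta=s_a(s)$, then $f_a'(\theta)=-s/(1-as)$ and $(1-as)^2=1+a^2-2a\theta$. Therefore
$$-f_a''(\theta)=(1+a^2-2a\theta)^{-3/2}=\frac1{\Gamma(3/2)}\int_0^\infty e^{2at\theta}\,e^{-(1+a^2)t}\sqrt t\,dt.$$
Proposition~\ref{prop-mass} and \eqref{GL2} show that for almost every $b$, we have $S(u,f_a)\geq1$ for all rational $a\in(-1,1)$. We may also assume that $b$ is generic for $(u,f_0)$.

The shear $(s,t)\mapsto(s+at,t)$ sends $(s,f(s))$ to $(s_a(s),f_a(s_a(s)))$. Thus it maps $L_{(u,f_0)}$ onto $L_{(u,f_a)}$. It follows that $b$ is generic for every $(u,f_a)$, and that $\Sigma_J(f_a)$ is the image of $\Sigma_J$ under $\sigma\mapsto(s_a(\sigma_i))_i$. The Jacobian of this map is $\Pi_a$. So \eqref{eq-fan} for the loop $(u,f_a)$ becomes \eqref{decomp}, while \eqref{mass-sigma} with $q=1$ becomes $S(u,f_a)=S_a$. As $S_a$ is continuous in $a$, \eqref{Sa} holds for all $a\in(-1,1)$.
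\end{proof}

The polytopes of Proposition~\ref{prop-shear} are dense among symmetric convex bodies. Hence it suffices to consider them when proving inequalities between continuous functionals of $K$.

Let $\lambda_K$ be the image of the measure $\frac{n!}{4^n}\,dx\,dy$ on $K\times K^\circ$ under $(x,y)\mapsto\langle x,y\rangle$. Thus
$$\lambda_K(\R)=\M(K),\qquad(n+1)(n+2)\int t^2\,d\lambda_K(t)=\B(K).$$
For a polytope as in Proposition~\ref{prop-shear}, define a measure $\lambda_a$ of total mass $S_a$ by
\begin{equation}\label{lambda-a}
\int\varphi\,d\lambda_a=\int\Pi_a(\sigma)\,\E\,\varphi\Big(\sum_i\tau_is_a(\sigma_i)\Big)\,d\mu(\sigma),
\end{equation}
where $\tau$ is uniformly distributed in the simplex $\{\tau\in\R^n_+:\sum_i\tau_i\leq1\}$. By \eqref{gap}, $h_J\leq1$ on this simplex. Taking $\Phi(t,h)=\varphi(t)\mathbf 1_{\{h\leq1\}}$ in \eqref{decomp} with $\varphi\geq0$, we obtain
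\begin{equation}\label{domination}
\lambda_a\leq\lambda_K\qquad\mbox{and}\qquad1\leq S_a\leq\M(K),\qquad|a|<1.
\end{equation}
In particular, $\M(K)\geq1$ for all symmetric convex bodies. This last conclusion needs only $a=0$, and hence only the case $r=1$ in Section~\ref{secChain}.

\section{Proof of Theorem~\ref{thm-low}}\label{secLow}

For $\sigma\in[-1,1]^n$ and $\tau\in\R^n_+$, let $H=\sum_i\tau_i\sigma_i$ and
\begin{equation}\label{def-G}
G=(H-m_1)^2+\frac23\,m_1(H-m_1)+\frac23\sum_i\tau_i(1-\sigma_i^2)-\frac13\,m_2.
\end{equation}
The following identity holds in every dimension.

\begin{lemma}\label{lem-identity}
If $K$ is as in Proposition~\ref{prop-shear}, then
$$4^n\B(K)=\sum_J\int_{\Sigma_J}\int_{\R^n_+}G\,e^{-h_J}\,d\tau\,d\sigma.$$
\end{lemma}
\begin{proof}
Write $[g]=\sum_J\int_{\Sigma_J}\int_{\R^n_+}g\,e^{-h_J}\,d\tau\,d\sigma$. By \eqref{def-B} and \eqref{decomp}, $[H^2]=4^n\B(K)$. Next, apply \eqref{decomp} with $\Phi(t,h)=e^{-h}$ and with $\Phi(t,h)=te^{-h}$. It shows that the polynomials
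$$a\mapsto[\Pi_a]\qquad\mbox{and}\qquad a\mapsto\Big[\Pi_a\cdot\Big(H+a\sum_i\tau_if(\sigma_i)\Big)\Big]$$
are constant. The coefficient of $a^2$ in the first and the coefficient of $a$ in the second give
$$[m_1^2-m_2]=0,\qquad\Big[\sum_i\tau_if(\sigma_i)-m_1H\Big]=0.$$
It remains to note that $G=H^2+\frac43\big(\sum_i\tau_if(\sigma_i)-m_1H\big)+\frac13(m_1^2-m_2)$.
\end{proof}

If $\tau_1,\dots,\tau_n$ are independent standard exponential variables, then $H$ has mean $m_1$ and variance $m_2$. Consequently,
\begin{equation}\label{iid}
\int_{\R^n_+}G\,e^{-\sum_i\tau_i}\,d\tau=\frac{2n}3\qquad\mbox{for every }\sigma.
\end{equation}
We call $\Omega\subseteq\R^n_+$ increasing if $\Omega+\R^n_+\subseteq\Omega$.

\begin{lemma}\label{lem-upset}
Let $n\leq4$, let $\sigma\in[-1,1]^n$, and let $\Omega\subseteq\R^n_+$ be an increasing Borel set of positive measure. If $\tau$ has density proportional to $\mathbf 1_\Omega\,e^{-\sum_i\tau_i}$, then $\E G\geq2/9$.
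\end{lemma}
\begin{proof}
Conditionally on the other coordinates, $\tau_i=c_i+\mathcal E$, where $c_i\geq0$ depends only on those coordinates and $\mathcal E$ is standard exponential. Set $\delta_i=\E c_i\geq0$ and $D=\sum_i\sigma_i\delta_i=\E H-m_1$. Then
\begin{equation}\label{EG}
\E G=\Var H+D^2+\frac23\,m_1D+\frac23\sum_i\delta_i(1-\sigma_i^2)+\frac{2n}3-m_2.
\end{equation}
We note that $G$ does not change if $\sigma$ is replaced by $-\sigma$.

Suppose first that all $\sigma_i\geq0$. Conditioning gives $\E[(\tau_i-c_i-1)(H-m_1)]=\sigma_i$. Since $H\geq0$, we deduce that $\E[(\tau_i-1)(H-m_1)]\geq\sigma_i-m_1\delta_i$. Multiplying by $\sigma_i$ and summing, we get
$$\Var H+D^2=\E(H-m_1)^2\geq m_2-m_1D.$$
We use this bound for two thirds of the term $\Var H+D^2$ in \eqref{EG}, and discard the remaining third. This gives $\E G\geq\frac{2n}3-\frac{m_2}3\geq\frac n3$.

Suppose now that $\sigma_+=\max_i\sigma_i$ and $\sigma_-=-\min_i\sigma_i$ are both positive, so that $n\geq2$. The law of $H$ is a mixture of translates of the law of $\sigma_+\mathcal E$. It is also a mixture of translates of the law of $-\sigma_-\mathcal E$. Hence its distribution function $F$ satisfies
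$$F'\leq\min\Big\{\frac{1-F}{\sigma_+},\frac F{\sigma_-}\Big\}.$$
Equality holds here for the variable $\sigma_+\mathcal E-\sigma_-\mathcal E'$, where $\mathcal E'$ is an independent copy of $\mathcal E$. So any two quantiles of $H$ are at least as far apart as the corresponding quantiles of that variable. Since $\Var H=\frac12\int_0^1\int_0^1(F^{-1}(v)-F^{-1}(w))^2\,dv\,dw$, we obtain $\Var H\geq\sigma_+^2+\sigma_-^2$. Therefore
\begin{equation}\label{var-part}
\Var H+\frac{2n}3-m_2\geq\frac{2n}3-(n-2)=2-\frac n3.
\end{equation}

We may assume that $D\leq0$. Then $|D|\leq\sum_{\sigma_i<0}|\sigma_i|\delta_i$. As $(1-s^2)/s$ decreases on $(0,1]$, it follows that $\sum_i\delta_i(1-\sigma_i^2)\geq|D|(1/\sigma_--\sigma_-)$. In addition, $m_1\leq n-1-\sigma_-$ and $1/\sigma_-\geq1$. Hence
$$D^2+\frac23\,m_1D+\frac23\sum_i\delta_i(1-\sigma_i^2)\geq D^2-\frac23(n-2)|D|\geq-\frac{(n-2)^2}9.$$
Together with \eqref{EG} and \eqref{var-part}, this gives $\E G\geq2-\frac n3-\frac{(n-2)^2}9$, which is at least $\frac29$ for $2\leq n\leq4$.
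\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-low}]
Let $K$ be as in Proposition~\ref{prop-shear}. By \eqref{gap}, the sets $\Omega_t=\{\tau\in\R^n_+:\sum_i\tau_i-h_J(\tau)>t\}$ are increasing, and
$$e^{-h_J}=e^{-\sum_i\tau_i}\Big(1+\int_0^\infty e^t\,\mathbf 1_{\Omega_t}\,dt\Big).$$
Thus \eqref{iid} and Lemma~\ref{lem-upset} imply
$$\int_{\R^n_+}G\,e^{-h_J}\,d\tau\geq\frac{2n}3+\frac29\Big(\int_{\R^n_+}e^{-h_J}\,d\tau-1\Big).$$
Integrate over $\Sigma_J$ and sum over $J$. By Lemma~\ref{lem-identity}, \eqref{def-M} and \eqref{decomp}, the result is
$$\B(K)\geq\frac{2n}3\,S_0+\frac29\big(\M(K)-S_0\big).$$
As $S_0\geq1$, this proves \eqref{eq-low}, which extends to all symmetric convex bodies by approximation. If equality holds in \eqref{eq-conj}, then $\M(K)=1$ by \eqref{eq-low}, and $K$ is a Hanner polytope by Theorem~\ref{thm-Mahler}. The converse was noted in the introduction.
\end{proof}

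\noindent{\bf Remark.} Lemma~\ref{lem-upset} fails for $n=5$. Take $\sigma=(1,1,1,1,-1)$ and $\Omega=\{\tau_1+\dots+\tau_4>t+2,\ \tau_5>t\}$. Then $\E G\to-2/3$ as $t\to\infty$.

\section{Proof of Theorems~\ref{thm-asym} and \ref{thm-stab}}\label{secAsym}

We start with a rough bound for the density of $\lambda_K$.

\begin{lemma}\label{lem-density}
Let $n\geq2$, and let $K\subseteq\R^n$ be a symmetric convex body. If $\lambda$ is a measure with $0\leq\lambda\leq\lambda_K$, then
$$(n+1)(n+2)\int t^2\,d\lambda(t)\geq c_0\,n\,\frac{\lambda(\R)^3}{\M(K)^2},\qquad c_0=\frac1{12\pi^2}.$$
\end{lemma}
\begin{proof}
After a linear map, the covariance matrix of $K$ is a multiple of the identity and $|K|=\omega_n$. Comparison with $B_2^n$ shows that for $x$ uniform in $K$, the variance of $\langle x,y\rangle$ is at least $\|y\|^2/(n+2)$. An even log-concave probability density with variance $v^2$ is bounded by $1/v$ (Hensley \cite{Hen}). So the density of $\langle x,y\rangle$ is at most $\sqrt{n+2}/\|y\|$.

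Define $R$ by $|K^\circ|=R^n\omega_n$. From $\M(K)\geq1$ and $n!\,\omega_n^2\leq(2\pi)^n$, we get $R\geq2/\pi$. The average of $1/\|y\|$ over $K^\circ$ is at most its average over $RB_2^n$, which is $\frac n{(n-1)R}\leq\pi$. Hence the density of $\lambda_K$ is at most $\Lambda=\pi\sqrt{n+2}\,\M(K)$. Finally, a measure of mass $m$ with density at most $\Lambda$ has second moment at least $m^3/(12\Lambda^2)$.
\end{proof}

Next we average over the shear parameter, for one $\sigma$ at a time. Set
$$X(a)=\sum_is_a(\sigma_i)=m_1+\frac a2(n-m_2),\qquad V(a)=\sum_is_a(\sigma_i)^2.$$
Fix a smooth function $\chi$ supported in $[1,2]$ with $\int\chi^2=1$. Let $\alpha=n^{-1/3}$, $\psi(a)=\alpha^{-1/2}\chi(a/\alpha)$ and $\rho=\psi^2$. Then $\rho$ is a probability density on $[\alpha,2\alpha]$.

\begin{lemma}\label{lem-average}
There is an absolute constant $C_1$ such that for $n\geq64$ and all $\sigma\in[-1,1]^n$,
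$$\int\rho\,(X^2+V)\,\Pi_a\,da\geq\int\Big[\Big(\frac{2n}3-C_1n^{2/3}\Big)\rho+\rho''-8(\psi')^2\Big]\Pi_a\,da.$$
\end{lemma}
\begin{proof}
On the support of $\rho$ we have $0<a\leq1/2$. Let
$$U(a)=-\frac d{da}\log\Pi_a=\sum_i\frac{\sigma_i}{1-a\sigma_i},\qquad W=X-U.$$
For smooth $g$ supported in $[\alpha,2\alpha]$, integration by parts gives $\int gU\,\Pi_a\,da=\int g'\,\Pi_a\,da$. Write $X^2=U(U+2W)+W^2$, and use this formula first with $g=\rho(U+2W)$ and then with $g=\rho'$. We obtain
\begin{align*}
\int\rho X^2\,\Pi_a\,da&=\int\big[\rho(U'+2W'+W^2)+2\rho'W+\rho''\big]\Pi_a\,da\\
&\geq\int\Big[\rho\Big(U'+2W'+\frac{W^2}2\Big)+\rho''-8(\psi')^2\Big]\Pi_a\,da,
\end{align*}
because $2\rho'W=4\psi\psi'W\geq-\frac12\rho W^2-8(\psi')^2$. With absolute implied constants,
$$U'=m_2+O(an),\qquad V=m_2+O(an),\qquad W=\frac a2(n-3m_2)+O(a^2n).$$
It follows that
$$U'+2W'+V=2X'-U'+V=n-m_2+O(an)=\frac{2n}3+\frac{2W}{3a}+O(an).$$
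Finally, $\frac{2W}{3a}+\frac{W^2}2\geq-\frac2{9a^2}$, and both $an$ and $a^{-2}$ are $O(n^{2/3})$ on $[\alpha,2\alpha]$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-stab} and \ref{thm-asym}]
Theorem~\ref{thm-asym} and the last claim of Theorem~\ref{thm-stab} follow from \eqref{eq-stab} and $\M(K)\geq1$. We prove \eqref{eq-stab} with $c=c_0/8$ and some $C\geq4$. We may assume that $n\geq2$ and that $K$ is as in Proposition~\ref{prop-shear}. Write $\M=\M(K)$.

Lemma~\ref{lem-density} with $\lambda=\lambda_K$ gives $\frac3{2n}\B(K)\geq\frac32c_0\M$. This implies \eqref{eq-stab} if $n<64$ or $\M\geq1/c_0$. So let $n\geq64$ and $\M<1/c_0$.

For $\tau$ uniform in the simplex, $(n+1)(n+2)\,\E(\sum_i\tau_is_a(\sigma_i))^2=X(a)^2+V(a)$. By \eqref{domination}, we may split $\lambda_K=\lambda_a+(\lambda_K-\lambda_a)$ and apply Lemma~\ref{lem-density} to the second part. Hence
$$\B(K)\geq\int(X^2+V)\,\Pi_a\,d\mu+c_0\,n\,\frac{(\M-S_a)^3}{\M^2}.$$
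Multiply by $\rho(a)$, integrate in $a$, and use Lemma~\ref{lem-average}. Since $S_a\leq1/c_0$ and $\int(|\rho''|+8(\psi')^2)\,da=O(n^{2/3})$, we obtain
$$\frac3{2n}\,\B(K)\geq\int\rho(a)\Big[S_a+c_0\,\frac{(\M-S_a)^3}{\M^2}\Big]da-Cn^{-1/3}.$$
The numbers $S_a-1$ and $\M-S_a$ are nonnegative by \eqref{domination}, and one of them is at least $(\M-1)/2$. In either case the bracket is at least $1+\frac{c_0}8(\M-1)^3/\M^2$. This proves \eqref{eq-stab}.
\end{proof}

\section{Proof of Theorem~\ref{thm-tail} and Corollary~\ref{cor-p}}\label{secTail}

Fix a smooth even function $\varphi:\R\to[0,1]$ that is nondecreasing on $[0,\infty)$ and equals $1$ outside some interval $[-R,R]$. Set $\varphi_0=\E\,\varphi(\sqrt{2/3}\,Z)$. Since $\varphi$ is even and monotone on $[0,\infty)$,
\begin{equation}\label{anderson}
\E\,\varphi(m+vZ)\geq\E\,\varphi(vZ),\qquad m\in\R,\ v\geq0.
\end{equation}
Let $A=n^{1/8}$, $I=[A,2A]$ and $I'=[A+\sqrt A,\,2A-\sqrt A]$. For $\alpha\in I$, put $a=\alpha/\sqrt n$ and
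$$\Psi(\alpha)=\E\,\varphi\Big(\sqrt n\sum_i\tau_is_a(\sigma_i)\Big),$$
where $\tau$ is uniform in the simplex, as in \eqref{lambda-a}.

\begin{lemma}\label{lem-gauss}
We have
\begin{equation}\label{ratio}
\liminf_{n\to\infty}\ \inf_{\sigma\in[-1,1]^n}\ \frac{\int_I\Pi_{\alpha/\sqrt n}\,\Psi(\alpha)\,d\alpha}{\int_{I'}\Pi_{\alpha/\sqrt n}\,d\alpha}\geq\varphi_0.
\end{equation}
\end{lemma}
\begin{proof}
Set $\xi=m_1/\sqrt n$ and $\kappa=m_2/n\in[0,1]$. Define
$$w(\alpha)=e^{-\xi\alpha-\kappa\alpha^2/2},\qquad m(\alpha)=\frac{X(a)}{\sqrt n}=\xi+\frac{1-\kappa}2\,\alpha.$$
We claim that, uniformly in $\sigma$ and in $\alpha\in I$,
\begin{equation}\label{approx}
\Pi_{\alpha/\sqrt n}=(1+o(1))\,w(\alpha),\qquad\Psi(\alpha)=\E\,\varphi\big(m(\alpha)+\sqrt\kappa\,Z\big)+o(1).
\end{equation}
The first relation follows from the Taylor expansion of $\log\Pi_a$, as $a^3n\to0$. For the second, write $\tau_i=\mathcal E_i/(\mathcal E_0+\dots+\mathcal E_n)$ with independent standard exponential variables. The denominator divided by $n$ tends to $1$ in probability, and $\sup_t|\varphi(ct)-\varphi(t)|\to0$ as $c\to1$. So we may replace $\tau_i$ by $\mathcal E_i/n$. Since $|s_a|\leq1$, Lindeberg's replacement argument then allows us to replace $\mathcal E_i$ by $1+Z_i$, with independent standard Gaussian $Z_i$, at the cost $O(n^{-1/2})$. Finally, $V(a)/n=\kappa+o(1)$. This proves \eqref{approx}.

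Consider a sequence of dimensions and points $\sigma$ along which the ratio in \eqref{ratio} tends to the lower limit. Passing to a subsequence, we may assume that $\kappa\to\kappa_\infty$, and that the same case below applies to all terms.

Suppose that $\kappa_\infty>0$. Then $w$ is proportional to the Gaussian density with mean $\alpha^*=-\xi/\kappa$ and variance $1/\kappa$. By \eqref{anderson} and \eqref{approx}, $\Psi$ is bounded below by a positive constant for large $n$. If $\alpha^*\leq A+\frac12\sqrt A$, then $w(\alpha)\leq e^{-\kappa A/8}\,w(\alpha-\frac12\sqrt A)$ on $I'$. So $\int_{I'}w=o(\int_Iw)$, and the ratio tends to infinity. The case $\alpha^*\geq2A-\frac12\sqrt A$ is symmetric.

In the remaining case, $I$ carries all but $o(1)$ of this Gaussian measure. Hence the ratio is at least
$$\E\,\varphi\Big(\frac{1-3\kappa}2\,\alpha^*+vZ\Big)-o(1),\qquad\mbox{where }v^2=\kappa+\frac{(1-\kappa)^2}{4\kappa}.$$
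If $\kappa_\infty=1/3$, then $v^2\to2/3$, and \eqref{anderson} gives the bound $\varphi_0-o(1)$. If $\kappa_\infty\neq1/3$, then $v$ is bounded while $|1-3\kappa|\,\alpha^*\to\infty$, so the expectation tends to $1$.

Suppose now that $\kappa_\infty=0$. The set $E=\{\alpha\in\R:|m(\alpha)|\leq R+1\}$ is an interval of length $L\to4(R+1)$, and $\Psi\geq1-o(1)$ on $I\setminus E$. If $E$ does not meet $I'$, the ratio is at least $1-o(1)$. Otherwise, for large $n$ the interval $E\cup(E+L)$ lies in $I$, and on it
$$(\log w)'(\alpha)=\frac{1-3\kappa}2\,\alpha-m(\alpha)\geq\frac A3.$$
Thus $\int_Ew=o(\int_{E+L}w)$, and again the ratio is at least $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tail}]
Let $K$ be as in Proposition~\ref{prop-shear}. By \eqref{lambda-a}, \eqref{domination} and Lemma~\ref{lem-gauss},
\begin{align*}
|I|\int\varphi(\sqrt n\,s)\,d\lambda_K(s)&\geq\int\int_I\Pi_{\alpha/\sqrt n}\,\Psi(\alpha)\,d\alpha\,d\mu\\
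&\geq(\varphi_0-o(1))\int_{I'}S_{\alpha/\sqrt n}\,d\alpha\geq(\varphi_0-o(1))\,|I'|,
\end{align*}
where the error term does not depend on $K$. Since $|I'|/|I|\to1$, approximation shows that
$$\int\varphi(\sqrt n\,s)\,d\lambda_K(s)\geq\varphi_0-o(1)$$
uniformly over all symmetric convex bodies $K\subseteq\R^n$. The indicator function of $\{|s|\geq t\sqrt{2/3}\}$ is approximated from below by functions $\varphi$ of the above type. Hence, for each $t\geq0$,
\begin{equation}\label{tail}
\liminf_{n\to\infty}\ \inf_K\ \lambda_K\Big(\Big\{s:|s|\geq t\sqrt{\tfrac2{3n}}\Big\}\Big)\geq\mathbb P(|Z|\geq t).
\end{equation}
Both sides are nonincreasing in $t$, and the right-hand side is continuous and tends to zero. Applying \eqref{tail} on a finite grid therefore gives the estimate uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-p}]
Multiply \eqref{tail} by $pt^{p-1}$ and integrate. Fatou's lemma gives
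$$\liminf_{n\to\infty}\ \inf_K\Big(\frac{3n}2\Big)^{p/2}\int|s|^p\,d\lambda_K(s)\geq\E|Z|^p.$$
For the cube, homogeneity in $y$ gives
$$\int|s|^p\,d\lambda_{B_\infty^n}(s)=\frac{n!}{\Gamma(n+p+1)}\ \E\Big|\sum_{i=1}^n\mathcal E_iX_i\Big|^p,$$
where the $X_i$ are uniform in $[-1,1]$, the $\mathcal E_i$ are standard exponential, and all these variables are independent. The summands are centered, have variance $2/3$, and have moments of all orders. By the convergence of moments in the central limit theorem, the right-hand side is $(1+o(1))\,(\frac2{3n})^{p/2}\,\E|Z|^p$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bal}
K. Ball: Isometric problems in $\ell_p$ and sections of convex sets. PhD thesis, University of Cambridge, 1986.

\bibitem{Bal2}
K. Ball: Some remarks on the geometry of convex sets. In: Geometric Aspects of Functional Analysis, Lecture Notes in Math.\ 1317, Springer, 1988.

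\bibitem{Bar}
M. Baran: Complex equilibrium measure and Bernstein type theorems for compact sets in $\R^n$. Proc. Amer. Math. Soc., 123 (1995), 485--494.

\bibitem{BPS}
K. J. B\"or\"oczky, K. Patsalos, C. Saroglou: On Ball's conjectured Santal\'o type inequality. arXiv:2602.20325.

\bibitem{FVW}
D. Faifman, C. Vernicos, C. Walsh: Volume growth of Funk geometry and the flags of polytopes. arXiv:2306.09268.

\bibitem{GH}
P. Griffiths, J. Harris: Principles of Algebraic Geometry. Wiley, 1978.

\bibitem{Hen}
D. Hensley: Slicing convex bodies -- bounds for slice area in terms of the body's covariance. Proc. Amer. Math. Soc., 79 (1980), 619--625.

\bibitem{LWZ}
H. Li, Y. Wan, Y. Zhang: Volume inequalities and matrix Mahler conjectures for inertia ellipsoids. arXiv:2612.28784.

\bibitem{MSW}
J. C. Mairhuber, I. J. Schoenberg, R. E. Williamson: On variation diminishing transformations on the circle. Rend. Circ. Mat. Palermo (2), 8 (1959), 241--270.

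\bibitem{OAI}
OpenAI: The symmetric Mahler conjecture and its equality cases. Preprint, September 2026, \texttt{github.com/openai/math}.

\end{thebibliography}
\end{document}
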